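\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Fibers of Projections and the Topology of Resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complement of a hypersurface of degree $D$ in $\PP^N$ can have Betti
numbers of size roughly $D^N$. For a union of hyperplanes they are smaller by a
factor of about $N!$. We prove that this factor is saved for every resultant
and every specialization of one. In particular, if $X$ is a projective variety
of dimension $n$, the space of linear projections $X\to\PP^n$ has total Betti
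number at most $\exp(c_n\deg X)$, whatever the ambient dimension.

In algebraic terms, we bound the growth of the powers of the Jacobian ideal of
a resultant by using the fibers of finite projections of $X$.

As a consequence, the smooth complete intersections of forms of degree $d$ in a
fixed smooth real projective $n$-fold fall into at most $\exp O(d^n)$
deformation classes. This is the exact order when they have dimension at least 4
and the $n$-fold has a real point.
\end{abstract}

\section*{Introduction}

Varieties are complex unless they are called real, and they may be reducible.
Betti numbers are taken with coefficients in any field, except that for real
loci we use $\ZZ/2$. We put
$$
c_n=(n+1)(n^2+n+2)/2 .
$$

Let $X\subset\PP^r$ be a projective variety of pure dimension $n$ and degree
$\Delta$. Its resultant, or Chow form, $R_X(u_0,\dots,u_n)$ is a polynomial of
degree $\Delta$ in each of $n+1$ linear forms $u_j$ on $\PP^r$. It vanishes
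exactly when the $u_j$ have a common zero on $X$. Thus the complement $U_X$ of
$R_X=0$, in the projective space of tuples $(u_0,\dots,u_n)$, parametrizes the
finite morphisms $X\to\PP^n$ given by linear projection.

\begin{theorem}\label{linear}
For every linear space $M$ of tuples, the Betti numbers of $U_X\cap M$ satisfy
$$
b_i(U_X\cap M)\leq \frac{(c_n\Delta)^i}{i!}.
$$
In particular their sum is at most $e^{c_n\Delta}$.
\end{theorem}

The point is the denominator. General estimates for the complement of a
hypersurface, such as those of Milnor \cite{Milnor} and Katz \cite{Katz}, see
only its degree and the number of variables. For fixed $n$ they bound the sum
by $O(\Delta)^{O(N)}$, where $N=\dim M$. The example of a smooth hypersurface
shows that no estimate of this kind can contain the factorial. The classical
case in which it does appear is that of a hypersurface with many components:

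\begin{theorem}[Warren \cite{Warren}]\label{warren}
There is an absolute constant $C$ such that, for any $\Delta\geq N$ real
polynomials of degree at most $\delta$ on $\RR^N$, the set where none of them
vanishes has at most $(C\delta\Delta/N)^N$ connected components.\qed
\end{theorem}

A product of $\Delta$ polynomials is a specialization of the resultant of a set
of $\Delta$ points. The question we answer is whether Warren's estimate survives
in positive dimension, where the resultant is usually irreducible. Our main
result says that it does, and Theorem \ref{linear} is the case $\delta=1$.

\begin{theorem}\label{main}
Suppose that the coefficients of $u_0(y),\dots,u_n(y)$ are forms of degree
$\delta\geq1$ in $y=(y_0,\dots,y_N)$, with $N\geq1$, and that
$$
h(y)=R_X(u_0(y),\dots,u_n(y))
$$
is not identically zero. Then $U=\{h\neq0\}\subset\PP^N$ has the homotopy type
of a CW complex of dimension at most $N$ with at most
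$$
\frac{\bigl(\delta c_n\Delta+(\delta-1)i\bigr)^i}{i!}
$$
cells of dimension $i$. The sum of the Betti numbers of $U$ is at most
$$
\bigl(e\delta(1+c_n\Delta/N)\bigr)^N,
$$
and is at most $e^{c_n\Delta}$ if $\delta=1$. If $h$ is real, these two bounds
also hold for $U(\RR)$.
\end{theorem}

Theorem \ref{linear} is sharp, apart from the value of $c_n$, for every
irreducible variety in the following range.

\begin{proposition}\label{sharp}
If $X$ is irreducible and nondegenerate of codimension $c\geq1$, there is a
linear space $M$ with $b_i(U_X\cap M)=\binom{\Delta-1}{i}$ for $0\leq i\leq c$.
\end{proposition}

Our main application is to a counting problem in real algebraic geometry. Fix a
smooth real projective variety $Z\subset\PP^s$ of pure dimension $n$, and let
$1\leq k\leq n$. Call a system $f=(f_1,\dots,f_k)$ of real forms of degree $d$
\emph{nonsingular} if the $f_i$ vanish transversally on $Z(\CC)$. The connected
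components of the space of nonsingular systems are the \emph{deformation
classes}. Systems in the same class have isotopic real zero sets.

How fast does the number of classes grow with $d$? Orevkov and Kharlamov
\cite{OK} studied this for plane curves, where they found $\exp\Theta(d^2)$
isotopy types, and discussed the problem in higher dimensions. The discriminant
has degree $O(d^n)$ and depends on $O(d^n)$ variables, so the general estimates
bound the number of deformation classes only by $\exp O(d^n\log d)$.
Theorem \ref{main} removes the logarithm for every $Z$ and in every
codimension, and it also applies to arbitrary subfamilies.

\begin{theorem}\label{ci}
There are constants $C,c>0$, depending only on $Z$, with the following
properties.
\begin{enumerate}
\item There are at most $\exp(Cd^n)$ deformation classes of nonsingular
systems of degree $d$.
\item If the coefficients of $f(y)$ are real forms of degree $\delta\geq1$ in
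$y_0,\dots,y_N$, then the set of $y\in\RR\PP^N$ for which $f(y)$ is nonsingular
has at most $\bigl(C\delta(1+d^n/N)\bigr)^N$ connected components.
\item If $Z(\RR)\neq\emptyset$ and $n-k\geq4$, then for $d\gg0$ the real zero
sets of nonsingular systems have at least $\exp(cd^n)$ homotopy types. Thus the
number of deformation classes is $\exp\Theta(d^n)$.
\end{enumerate}
\end{theorem}

We prove no lower bound when $n-k\leq3$. For points, curves and surfaces of high
codimension, a matching one would require invariants finer than the topology of
the real locus.

The upper bound extends to singular sets if we count homotopy types. Here the
theorem of Basu and Vorobjov \cite{BV} gives $\exp O(d^n\log d)$.

\begin{corollary}
The subsets of $Z(\RR)$ defined by any number of real equations of degree $d$
have at most $\exp O(d^n)$ homotopy types.
\end{corollary}

\begin{proof}
Let $g$ be the sum of the squares of the equations, and let $q=\sum x_i^2$. A
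sufficiently small $\epsilon>0$ is a regular value of $g/q^d$ on $Z(\RR)$, and
the zero set of $g$ is homotopy equivalent to $\{G\leq0\}$, where
$G=g-\epsilon q^d$ (see Durfee \cite{Durfee}). A small perturbation makes $G$
nonsingular without changing this manifold with boundary. Its diffeomorphism
type then depends only on the deformation class of $G$, and we apply
Theorem \ref{ci} in degree $2d$.
\end{proof}

For sparse polynomials the volume replaces $d^n$, and the constant is explicit.

\begin{corollary}
Let $A$ be a finite set that affinely generates $\ZZ^n$, and let $\Vol(A)$ be
the normalized volume of its convex hull. In the projective space of real
polynomials with support in $A$, the complement of the $A$-discriminant has at
most $\exp(c_n\Vol(A))$ connected components.
\end{corollary}

\begin{proof}
The toric variety $X$ of $A$ has degree $\Vol(A)$. The principal
$A$-determinant $R_X(f,x_1\partial_1f,\dots,x_n\partial_nf)$ is nonzero and
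divisible by the $A$-discriminant \cite[Chapter 10]{GKZ}. Each component in
question therefore contains a component of its real complement, and
Theorem \ref{main} applies with $\delta=1$.
\end{proof}

Section \ref{gradient} gives the proofs of Theorem \ref{main} and
Proposition \ref{sharp}. We deduce the upper bounds in Theorem \ref{ci}, and
construct the examples for the lower bound, in Section \ref{real}.

\section{The Gradient of a Resultant}\label{gradient}

We keep the notation of Theorem \ref{main} and set $D=(n+1)\Delta$. By Euler's
formula the partial derivatives of $h$ define a morphism $\nabla h:U\to\PP^N$.
Let $\mu(h)$ be its degree, taken to be 0 if it is not dominant. The link with
topology is the following result, in which $h$ need not be reduced.

\begin{theorem}[Dimca-Papadima {\cite[Theorem 1]{DP}}]\label{DP}
Let $h$ be any nonconstant form, let $U=\{h\ne0\}\subset\PP^N$, and let $P$ be a
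general hyperplane. Up to homotopy, $U$ is obtained from $U\cap P$ by attaching
$\mu(h)$ cells of dimension $N$.\qed
\end{theorem}

Huh \cite{Huh} identifies the resulting numbers of cells with the mixed
multiplicities of the maximal ideal and the Jacobian ideal $J$ of $h$. Thus what
we must bound is the asymptotic growth of the powers of $J$.

When $h$ is a product, one can count the critical points of $\log h$ by working
with the reciprocals of the factors. This is familiar from the theory of maximum
likelihood degrees; see Catanese-Ho\c sten-Khetan-Sturmfels \cite{CHKS}. Our $h$
need not factor. However, after we order the points in the fibers of the
projection over the $n+1$ coordinate points of $\PP^n$, the classical Poisson
formula makes $d\log h$ a sum of $D$ simple terms.

Let $\alpha=(j,a)$ run over the $D$ pairs with $0\leq j\leq n$ and
$1\leq a\leq\Delta$, and write $u_\alpha=u_j$.

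\begin{proposition}\label{ordering}
There are an irreducible projective variety $Y$, a generically finite
surjection $\pi:Y\to\PP^N$, and morphisms $p_\alpha:Y\to X$ with the following
properties. Put $H=\pi^*\cO(1)$ and $L_\alpha=p_\alpha^*\cO(1)$, written
additively.
\begin{enumerate}
\item On $\pi^{-1}(U)$ no $u_\alpha(p_\alpha)$ vanishes, and
$$
\frac{\partial\log h}{\partial y_l}
=\sum_\alpha\frac{(\partial u_\alpha/\partial y_l)(p_\alpha)}{u_\alpha(p_\alpha)}
\qquad(0\leq l\leq N).
$$
\item The line bundle $nD\delta H-\sum_\alpha L_\alpha$ has a nonzero section.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ be the generic point of $\PP^N$, and work over an algebraic closure of
its function field. For each $j$ let $R_j(w)$ be the form of degree $\Delta$
obtained from $R_X(u_0(y),\dots,u_n(y))$ on replacing $u_j(y)$ by a variable
linear form $w$. It is nonzero because $R_j(u_j)=h$. It vanishes exactly when $w$
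has a zero on
$$
\Gamma_j=X\cap\{u_i=0\text{ for all }i\neq j\}.
$$
Hence $\Gamma_j$ is finite, and
\begin{equation}\label{poisson}
R_j(w)=\gamma_j\prod_{a=1}^{\Delta}w(p_{j,a})
\end{equation}
for a nonzero scalar $\gamma_j$ and points $p_{j,a}\in\Gamma_j$, not necessarily
distinct. Take $Y$ to be the closure of the point $(y,(p_\alpha))$ in
$\PP^N\times X^D$.

The equations $u_i(p_{j,a})=0$ for $i\ne j$ hold on all of $Y$. Over $U$ the
$u_i$ have no common zero on $X$, so $u_j(p_{j,a})\neq0$ there. By
(\ref{poisson}), the derivative of $\log R_X$ with respect to its $j$-th argument,
in the direction $w$, is $\sum_a w(p_{j,a})/u_j(p_{j,a})$. The chain rule gives
the formula of part 1 at the generic point of $Y$, and hence on all of
$\pi^{-1}(U)$.

For part 2, view $R_j$ as a section of $\Sym^\Delta\CC^{r+1}\otimes\cO(n\Delta\delta H)$,
and view $\prod_a p_{j,a}$ as a section of
$\Sym^\Delta\CC^{r+1}\otimes\cO(\sum_aL_{j,a})$. The latter vanishes nowhere,
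because a product of nonzero linear forms is nonzero. Thus their ratio
$\gamma_j$ is a regular nonzero section of $n\Delta\delta H-\sum_aL_{j,a}$. The
product of the $\gamma_j$ is the section required.
\end{proof}

The degree of $\pi$ may be very large, but it cancels from the following
estimate.

\begin{proposition}\label{polar}
We have
$$
\mu(h)\leq\frac{\bigl(\delta c_n\Delta+(\delta-1)N\bigr)^N}{N!}.
$$
\end{proposition}

\begin{proof}
We may assume that $\mu(h)>0$. Let $m=\deg\pi$, so that $H^N=m$.

Let $\rho:\Pi\to Y$ be the bundle of lines in $\bigoplus_\alpha\cO(-L_\alpha)$,
and let $\xi$ be the dual of its tautological line bundle. Then $\Pi$ is
irreducible of dimension $N+D-1$. A point of $\Pi$ consists of a point of $Y$
together with vectors $q_\alpha\in\CC^{r+1}$ on the lines $p_\alpha$, not all zero,
up to a common scalar. The coordinates of the $q_\alpha$ are sections of $\xi$
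without common zeros, so $\xi$ is globally generated.

Consider the $D-1$ equations which say that $u_\alpha(q_\alpha)$ is independent
of $\alpha$. They are sections of $\xi+\delta H$. By Proposition \ref{ordering}
they have exactly one solution over each point of $\pi^{-1}(U)$, namely
$q_\alpha=p_\alpha/u_\alpha(p_\alpha)$. At this solution the sections
$$
G_l=\sum_\alpha(\partial u_\alpha/\partial y_l)(q_\alpha)
$$
of $\xi+(\delta-1)H$ are homogeneous coordinates for $\nabla h$.

Let $z\in\PP^N$ be general. It has $\mu(h)$ preimages under $\nabla h$, and each
of these has $m$ preimages in $Y$. Apply $N$ linear forms defining $z$ to
$(G_0,\dots,G_N)$. We now have $\dim\Pi$ sections in all, and their common zeros
over $U$ are exactly $m\mu(h)$ points.

The number of isolated common zeros of $\dim\Pi$ sections of globally generated
line bundles is at most the intersection number of the bundles. Indeed, an
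isolated zero persists under a small perturbation of the sections, and general
sections meet properly. Therefore
$$
m\mu(h)\leq(\xi+\delta H)^{D-1}\,(\xi+(\delta-1)H)^N .
$$
The Segre classes of a sum of line bundles \cite[Chapter 3]{Fulton} are given by
$\rho_*(\xi^{D-1+k})=\sum_{|\kappa|=k}L^\kappa$, where
$L^\kappa=\prod_\alpha L_\alpha^{\kappa_\alpha}$. If $a_l$ is the coefficient of
$t^l$ in $(1+\delta t)^{D-1}(1+(\delta-1)t)^N$, we obtain
\begin{equation}\label{segre}
m\mu(h)\leq\sum_{k=0}^N a_{N-k}\sum_{|\kappa|=k}L^\kappa H^{N-k}.
\end{equation}
Since $1+\beta t$ is bounded coefficientwise by $e^{\beta t}$ for $\beta\geq0$,
\begin{equation}\label{coeff}
a_l\leq\frac{(\delta D+(\delta-1)N)^l}{l!}.
\end{equation}

It remains to find a factor $1/k!$ in the inner sum of (\ref{segre}). Put
$\Lambda=\sum_\alpha L_\alpha$. Both $\Lambda$ and $H$ are globally generated, and
$nD\delta H-\Lambda$ is effective. Thus
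$\Lambda^kH^{N-k}\leq nD\delta\,\Lambda^{k-1}H^{N-k+1}$ for $k\geq1$, and so
$$
\sum_{|\kappa|=k}\frac{k!}{\prod_\alpha\kappa_\alpha!}\,L^\kappa H^{N-k}
=\Lambda^kH^{N-k}\leq m(nD\delta)^k .
$$
Every term on the left is non-negative. A term vanishes if some
$\kappa_\alpha>n$, because $L_\alpha$ is pulled back from $X$. For the other
terms the inequality of arithmetic and geometric means gives
$\kappa_\alpha!\leq((n+1)/2)^{\kappa_\alpha}$. Hence
\begin{equation}\label{complete}
\sum_{|\kappa|=k}L^\kappa H^{N-k}
\leq\frac m{k!}\left(\frac{n(n+1)}2D\delta\right)^k .
\end{equation}
Substitute (\ref{coeff}) and (\ref{complete}) in (\ref{segre}), divide by $m$,
and use the binomial theorem. The result follows from
$D(1+n(n+1)/2)=c_n\Delta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{linear}]
Choose a general flag $\PP^0\subset\dots\subset\PP^N$. The restriction of the
$u_j(y)$ to each $\PP^i$, $i\geq1$, again satisfies our hypotheses. Applying
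Theorem \ref{DP} and Proposition \ref{polar} at each step gives the bound on the
number of cells.

For $\delta=1$ the number of $i$-cells is at most $(c_n\Delta)^i/i!$, which proves
Theorem \ref{linear}. In general, put $x=\delta(c_n\Delta+N)\geq N$. The total
number of cells is at most
$$
\sum_{i=0}^N\frac{x^i}{i!}\leq\Bigl(\frac xN\Bigr)^N\sum_{i=0}^N\frac{N^i}{i!}
\leq\Bigl(\frac{ex}N\Bigr)^N.
$$
Finally, if $h$ is real then $U(\RR)$ is the fixed locus of complex conjugation on
$U$. By the Smith inequality \cite[Chapter III]{Bredon}, the sum of its Betti
numbers mod 2 is at most that of $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
General linear forms $\ell_1,\dots,\ell_n$ cut $X$ in points $p_1,\dots,p_\Delta$
that are in linearly general position in a $\PP^c$. Let $w$ range over a
complement to the span of the $\ell_j$, and let $M$ consist of the tuples
$(w,w(p_1)\ell_1,\dots,w(p_1)\ell_n)$. Then $U_X\cap M$ is defined by
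$\prod_aw(p_a)\neq0$. It is the complement of $\Delta$ hyperplanes in general
position in $\PP^c$, which has the stated Betti numbers \cite{Hattori}.
\end{proof}

\section{Real Complete Intersections}\label{real}

For the upper bounds it is enough to find a resultant that vanishes on the
discriminant.

\begin{proof}[Proof of Theorem \ref{ci}, parts 1 and 2]
The affine cone over $Z$ is smooth away from its vertex. We may therefore choose
real derivations $\theta_1,\dots,\theta_t$ of the homogeneous coordinate ring of
$Z$, all raising degrees by the same integer $a\geq0$, that span the tangent
space at every other point of the cone.

Let $\lambda_1,\dots,\lambda_k$ be coordinates on $\PP^{k-1}$, and let $X$ be
$Z\times\PP^{k-1}$, embedded by the forms of bidegree $(d+a,1)$. Its dimension is
$\nu=n+k-1$, and its degree is
$$
\Delta=\binom{\nu}{n}(d+a)^n\deg Z=O(d^n).
$$
To a system $f$ we attach the sections
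$$
\sum_i\lambda_i\theta_l(f_i)\quad(\text{all }l),\qquad
x_b^a\lambda_jf_i\quad(\text{all }b,i,j).
$$
These are linear forms on $X$, and they depend linearly on $f$. They have a common
zero exactly when $f$ is singular.

Let $f(y)$ be a family as in part 2, and let $\Omega\subset\RR\PP^N$ be the open
set where it is nonsingular. We may assume that $\Omega$ contains a point $y^0$.
Choose $\nu+1$ real linear combinations $u_0,\dots,u_\nu$ of the sections above
that have no common zero on $X$ when $f=f(y^0)$. The form $h(y)=R_X(u(y))$ is
nonzero, and is real up to a scalar. The set $U(\RR)$ is contained in $\Omega$ and
is dense in $\RR\PP^N$. Hence $\Omega$ has no more components than $U(\RR)$, and
Theorem \ref{main} gives part 2.

For part 1, use the linear family of all systems. The number of components in its
projectivization is at most $e^{c_\nu\Delta}$, and passing to the vector space at
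most doubles this number.
\end{proof}

For the lower bound we encode the binary digits of an integer in the homology of
a manifold made from finitely many kinds of pieces. We then realize each piece at
the scale $1/d$. Placing many bounded local models in one variety is a standard
way to get lower bounds; compare Orevkov-Kharlamov \cite{OK} and
Gayet-Welschinger \cite{GW}.

Fix $m\geq4$. A \emph{block} is a smooth function $\phi(t,z)$ on
$[0,1]\times\RR^m$ that has 0 as a regular value, equals 1 for $|z|\geq1$, and is
independent of $t$ near each end. Blocks whose ends agree can be concatenated.

\begin{proposition}\label{blocks}
There are four blocks with the following property. For every $L\geq1$ and
$0\leq a<2^L$, some concatenation of $L+2$ of them is a function $\phi_a$ on
$[0,L+2]\times\RR^m$ that equals 1 near both ends, and whose zero set $W_a$ is a
closed connected manifold with $H_1(W_a,\ZZ)=\ZZ/a$.
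\end{proposition}

\begin{proof}
Let $G$ be a wedge of two circles, with homology classes $g,g'$. For
$\epsilon=0,1$, let $K_\epsilon$ be the mapping cylinder of a piecewise linear map
$G\to G$ that induces
$$
g\mapsto g+\epsilon g',\qquad g'\mapsto2g'.
$$
Let $K_-$ and $K_+$ each be $G$ with a disc attached along its first circle.

Fix a copy of $G$ in the open unit ball of $\RR^m$. Since $m+1\geq5$, general
position lets us embed these four 2-complexes, with collars added, in
$[0,1]\times\{|z|<1\}$. We do this so that $K_0$ and $K_1$ agree with
$[0,1]\times G$ near both ends, while $K_-$ does so near the right end and $K_+$
near the left, each missing the other end. Take smooth regular neighborhoods
\cite{Hirsch} that near these ends are products with one fixed neighborhood of
$G$. Write them as $\{\phi\leq0\}$ for blocks $\phi$ with matching ends.

Now concatenate $K_-,K_{\epsilon_1},\dots,K_{\epsilon_L},K_+$, where
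$a=\sum\epsilon_j2^{L-j}$. The class $g$ in the first copy of $G$ becomes $g+ag'$
in the last. Thus the resulting connected 2-complex has first homology
$\ZZ^2/(g+ag',g)=\ZZ/a$.

This complex is homotopy equivalent to the compact $(m+1)$-manifold
$V=\{\phi_a\leq0\}$, whose boundary is $W_a$. By duality,
$H_i(V,W_a)=H^{m+1-i}(V)=0$ for $i\leq2$. So $W_a$ is connected and
$H_1(W_a)=H_1(V)$.
\end{proof}

We will use the following case of the multivariate Jackson theorem of
Bagby-Bos-Levenberg \cite{BBL}. Suppose that $\psi$ is a $C^2$ function supported in
the unit cube of $\RR^n$, with second derivatives bounded by $E$. Then there is a
polynomial $P$ of degree at most $d$ such that, on the cube,
\begin{equation}\label{jackson}
|\psi-P|=O(E/d^2),\qquad|\nabla\psi-\nabla P|=O(E/d),
\end{equation}
with constants depending only on $n$.

\begin{proof}[Proof of Theorem \ref{ci}, part 3]
Put $m=n-k$. Consider the $n$-dimensional tube
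$$
T=[0,L+2]\times[-2,2]^m\times[-2,2]^{k-1}
$$
and the map $\Phi_a(t,z,w)=(\phi_a(t,z),w)$ from $T$ to $\RR^k$. It vanishes
transversally along $W_a\times\{0\}$.

Only four blocks occur, so the following choices can be made uniformly in $L$ and
$a$. There are a tubular neighborhood of $W_a$ and a constant $\eta>0$ such that
any map that is $\eta$-close to $\Phi_a$ in the $C^1$ norm on this neighborhood
has there a compact transversal zero set diffeomorphic to $W_a$. Without changing
$\Phi_a$ on the neighborhood, we can cut it off near $\partial T$ and keep its
$C^2$ norm bounded.

Fold $T$ into a cube of side $S=O(L^{1/n})$ by following a path that runs back
and forth through the cubical grid. Such an embedding is made from finitely many
straight and bent pieces. It and its inverse therefore have first and second
derivatives bounded independently of $L$. Transport $\Phi_a$ to the cube, extend
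it by zero, and rescale to the unit cube. The resulting map has second
derivatives of size $O(S^2)$.

By (\ref{jackson}) we can approximate this map by $k$ polynomials of degree at most
$d$. For $S\leq d$ the error, measured in the $C^1$ norm on $T$, is $O(S/d)$. It
is less than $\eta$ if $L=\lfloor c'd^n\rfloor$ for a sufficiently small constant
$c'>0$.

Near a point of $Z(\RR)$, some $n$ affine linear functions on an affine chart of
$\PP^s$ are local coordinates. After scaling them, we may assume that the
coordinate neighborhood contains the unit cube. Substitute these functions in our
polynomials and homogenize. A small perturbation makes the resulting system of
forms of degree $d$ nonsingular, by Bertini's Theorem.

Thus each of the $2^L$ manifolds $W_a$ occurs as a connected component of the real
zero set of a nonsingular system, and no two of them are homotopy equivalent. One
such zero set has only $d^{O(1)}$ components \cite{Milnor}. Hence there are at
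least $2^L/d^{O(1)}\geq\exp(cd^n)$ homotopy types for $d\gg0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBL} T. Bagby, L. Bos and N. Levenberg, Multivariate simultaneous
approximation. Constr. Approx. 18 (2002), 569--577.

\bibitem{BV} S. Basu and N. Vorobjov, On the number of homotopy types of fibres
of a definable map. J. London Math. Soc. 76 (2007), 757--776.

\bibitem{Bredon} G. Bredon, \emph{Introduction to Compact Transformation
Groups}. Academic Press, 1972.

\bibitem{CHKS} F. Catanese, S. Ho\c sten, A. Khetan and B. Sturmfels, The maximum
likelihood degree. Amer. J. Math. 128 (2006), 671--697.

\bibitem{DP} A. Dimca and S. Papadima, Hypersurface complements, Milnor fibers
and higher homotopy groups of arrangements. Ann. of Math. 158 (2003), 473--507.

\bibitem{Durfee} A. Durfee, Neighborhoods of algebraic sets. Trans. Amer. Math.
Soc. 276 (1983), 517--530.

\bibitem{Fulton} W. Fulton, \emph{Intersection Theory}. Second edition,
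Springer, 1998.

\bibitem{GW} D. Gayet and J.-Y. Welschinger, Lower estimates for the expected
Betti numbers of random real hypersurfaces. J. London Math. Soc. 90 (2014),
105--120.

\bibitem{GKZ} I. Gelfand, M. Kapranov and A. Zelevinsky, \emph{Discriminants,
Resultants, and Multidimensional Determinants}. Birkh\"auser, 1994.

\bibitem{Hattori} A. Hattori, Topology of $\CC^n$ minus a finite number of affine
hyperplanes in general position. J. Fac. Sci. Univ. Tokyo 22 (1975), 205--219.

\bibitem{Hirsch} M. Hirsch, Smooth regular neighborhoods. Ann. of Math. 76
(1962), 524--530.

\bibitem{Huh} J. Huh, Milnor numbers of projective hypersurfaces and the
chromatic polynomial of graphs. J. Amer. Math. Soc. 25 (2012), 907--927.

\bibitem{Katz} N. Katz, Sums of Betti numbers in arbitrary characteristic.
Finite Fields Appl. 7 (2001), 29--44.

\bibitem{Milnor} J. Milnor, On the Betti numbers of real varieties. Proc. Amer.
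Math. Soc. 15 (1964), 275--280.

\bibitem{OK} S. Orevkov and V. Kharlamov, Asymptotic growth of the number of
classes of real plane algebraic curves when the degree increases. J. Math. Sci.
113 (2003), 666--674.

\bibitem{Warren} H. Warren, Lower bounds for approximation by nonlinear
manifolds. Trans. Amer. Math. Soc. 133 (1968), 167--178.

\end{thebibliography}

\end{document}
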